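\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[equation]{Example}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\fd}{mod}
\DeclareMathOperator{\Ab}{Ab}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Mat}{Mat}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\DD}{\mathbb{D}}
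\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\free}{\kk\langle s,t\rangle}

\title[The tame--wild dichotomy for constrained representations]
{Length categories and the tame--wild dichotomy for constrained representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the tame--wild dichotomy for every category of finite dimensional modules, over a finitely generated algebra over an algebraically closed field, that is cut out by finitely many linear exactness conditions. Here tame means that the indecomposables of each dimension lie on finitely many curves. This covers grid representations with prescribed monomorphisms and epimorphisms, both parts of any hereditary cotorsion pair, and Gorenstein projective modules over Gorenstein algebras. In the wild case we construct a representation embedding with a definable left inverse, which proves Prest's conjecture that wild algebras have an undecidable theory of modules. The proof replaces matrix reductions by a length category attached to the generic member of a family.
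\end{abstract}

\maketitle

\section{Introduction}

Clustering a data set over a range of scales and density thresholds produces a diagram of finite sets indexed by a rectangular grid. Passing to vector spaces turns it into a representation of the commutative grid, and one would like to understand the data through the indecomposable summands of this representation. Except for thin or very small grids, classifying all indecomposables is a wild problem. But the representations arising from clustering obey a constraint: increasing the scale can only merge clusters, so the horizontal maps are surjective.

Bauer, Botnan, Oppermann and Steen \cite{BBOS20} determined how much such constraints help. Using a cotorsion torsion triple, they identified the constrained representations, up to finitely many indecomposables, with all representations of a smaller grid. From this they obtained a complete list of the finite, tame and wild cases.

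That these are the only possibilities is a consequence of their equivalence, because Drozd's tame--wild theorem \cite{Dro80} applies to the smaller grid. It does not apply to subcategories. For other constraints there need not be a smaller grid, and one could hope for an intermediate behavior: families with several parameters, but no copy of the classification problem for pairs of matrices. We show that this never happens.

\begin{ex}\label{ex:constraints}
The constraints we have in mind, for a representation $M$ of a finite poset, include the following.
\begin{itemize}
\item A given structure map is injective, or surjective.
\item For a given commutative square, $M_a\to M_b\oplus M_c\to M_d$ is exact.
\item Two given subspaces, built from the structure maps by taking images, preimages, sums and intersections, coincide.
\item $\Ext^i(X,M)=0$, or $\Ext^i(M,X)=0$, for a given $X$ and $i\geq0$.
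\end{itemize}
\end{ex}

\subsection{From constraints to functors}

Throughout, $\kk$ is an algebraically closed field of arbitrary characteristic, algebras and functors are $\kk$-linear, and $\otimes$ means $\otimes_\kk$. For an algebra $A$, we write $\Mod A$ for the category of left modules and $\fd A$ for the finite dimensional ones. Each condition in Example~\ref{ex:constraints} says that a functor of the following kind vanishes on $M$.

\begin{defn}
A functor $\Mod A\to\Mod\kk$ is \emph{coherent} if it is the cokernel of $\Hom_A(f,-)$ for a morphism $f$ of finitely presented modules. A full subcategory of $\fd A$ is \emph{constructible} if it consists of the modules on which some coherent functor vanishes.
\end{defn}

Taking direct sums of functors shows that finite intersections of constructible subcategories are constructible. They need not be closed under extensions, submodules or quotients.

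\begin{defn}
Let $\cC\subseteq\fd A$ be constructible.
\begin{enumerate}
\item $\cC$ is \emph{tame} if for each $d$ there are finitely many finitely generated commutative domains $R_i$ of Krull dimension at most one, and $A$-$R_i$-bimodules $T_i$ that are free of rank $d$ over $R_i$, such that every $d$-dimensional indecomposable in $\cC$ is isomorphic to $T_i\otimes_{R_i}R_i/\mm$ for some $i$ and some maximal ideal $\mm$.
\item $\cC$ is \emph{wild} if there is an $A$-$\free$-bimodule $T$, free of finite rank over $\free$, such that $T\otimes_{\free}-$ maps $\fd\free$ into $\cC$, preserves indecomposability, and keeps non-isomorphic modules non-isomorphic.
\end{enumerate}
\end{defn}

Finite type counts as tame here. Drozd's definition asks for rational curves. This cannot be required of subcategories, even over finite dimensional algebras; see Example~\ref{ex:elliptic}.

\begin{thm}[See Theorem~\ref{thm:main}]\label{thm:intro}
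Let $A$ be a finitely generated $\kk$-algebra. Every constructible subcategory of $\fd A$ is either tame or wild, and not both.

In the wild case, $T$ can be chosen so that every $\free$-module $N$ is recovered from $T\otimes_{\free}N$ by one fixed coherent functor with two endomorphisms.
\end{thm}

In particular, any finite list of constraints as in Example~\ref{ex:constraints} defines a tame or a wild category, and a single two-parameter family of indecomposables is enough for wildness. The theorem also applies to the subcategories of homological algebra.

\begin{cor}[See Corollary~\ref{cor:homological}]
For a finite dimensional algebra, each of the following is tame or wild: the three parts of a cotorsion torsion triple, the two parts of a hereditary cotorsion pair, the modules of projective dimension at most $n$, and, if the algebra is Iwanaga--Gorenstein, the Gorenstein projective modules.
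\end{cor}

The last part of Theorem~\ref{thm:intro} is of interest already for $\cC=\fd A$. Prest conjectured that wild algebras have an undecidable theory of modules \cite[Chapter~17]{Pre88}. Gregory and Prest \cite{GP16} proved this for finitely controlled wild algebras. We obtain it in general.

\begin{cor}[See Corollary~\ref{cor:prest}]
If $A$ is a wild finite dimensional $\kk$-algebra, then $\Mod A$ interprets $\Mod\free$. If moreover $\kk$ is computable, the first-order theory of $A$-modules is undecidable.
\end{cor}

\subsection{Length categories and definable parameters}

The generic member of a family of modules is a module $M$ over a function field. We consider the category $\cL_M$ of coherent functors modulo those vanishing on $M$. Its objects have finite length, and we examine its simple objects and their extensions.

The endomorphisms of a simple object are the parameters of the family that can be read off by linear algebra. If two of them commute and are algebraically independent, we find a wild family by thickening the given one along a grid representation with surjective maps. Otherwise the endomorphism rings are function fields of curves, and each $\Ext^1$ between simple objects is a module over a Dedekind domain. If one of these modules has torsion, we find a wild family of invariant subspaces of nilpotent operators. If none has, then $M$ is determined by its values on the simple objects, and an indecomposable $M$ is defined over a curve.

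\begin{remark}
The dichotomy for $\fd A$ with $A$ finite dimensional is due to Drozd \cite{Dro80}; see also Crawley-Boevey \cite{CB88}. We do not use it. Our argument reproves it, except for the rationality of the curves. Drozd's method of matrix reductions has been extended to Cohen--Macaulay modules over curve singularities \cite{DG92}, to derived categories \cite{BD03}, and to modules filtered by standard modules \cite{BPS}. Iovanov \cite{Iov18} deduced from Drozd's theorem a dichotomy for infinite dimensional algebras in which the composition factors are fixed within each family. Kvamme \cite{Kva24} surveys the known cases for monomorphism categories. We are not aware of an earlier dichotomy for constructible subcategories, or for Gorenstein projective modules in general.

The term \emph{constructible} is taken from Schlegel \cite{Sch25}, who studies Brauer--Thrall questions for such subcategories. The idea that representation type is governed by modules of finite length over their endomorphism rings is Crawley-Boevey's \cite{CB91,CB92}, and the length categories we use are standard in that theory \cite{Kra98,Pre09}. Our two sources of wildness resemble the minimal wild configurations in \cite{Dro80,CB88}. The wildness of commuting pairs of matrices \cite{GP69} and of invariant subspaces \cite{RS06} is known; we need versions that can be decoded in the presence of other summands. Finally, the summands of zeroth persistent homology studied in \cite{BBOS26} are not defined by the vanishing of a functor, and we make no claim about them.
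\end{remark}

\section{Preliminary results on coherent functors and length categories}

In this section and the next, we fix a finitely generated algebra $A$, a coherent functor $Z_0$, and $\cC=\{M\in\fd A\mid Z_0(M)=0\}$.

\subsection{Coherent functors and points}

The coherent functors form the free abelian category on $A$, in the following sense.

\begin{prop}[{\cite{Ade73,Kra98}; see also \cite[Chapters~10 and~18]{Pre09}}]\label{prop:free}
The coherent functors form an abelian category $\Ab(A)$, with pointwise kernels and cokernels. It contains the forgetful functor $U$, and every object is a subquotient of some $U^n$.

For any algebra $B$, sending an $A$-$B$-bimodule $M$ to $F\mapsto F(M)$ is an equivalence from $A$-$B$-bimodules to exact functors from $\Ab(A)$ to right $B$-modules. Its inverse is evaluation at $U$.
\end{prop}

For $Z\in\Ab(A)$, we write $\Ab(A)/Z$ for the quotient by the Serre subcategory generated by $Z$. Its objects and morphisms can be evaluated on any module on which $Z$ vanishes.

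\begin{defn}
Let $K$ be a division algebra over $\kk$. A \emph{$K$-point} is an $A$-$K$-bimodule $M$, finite dimensional over $K$, with $Z_0(M)=0$. We denote by $\cL_M$ the quotient of $\Ab(A)$ by the Serre subcategory $\{F\mid F(M)=0\}$.
\end{defn}

Evaluation at $M$ is an exact faithful functor from $\cL_M$ to finite dimensional right $K$-spaces. So a morphism in $\cL_M$ is zero, or invertible, if and only if its value is, and every object has finite length. The simple objects are the finitely many composition factors of $U$.

\begin{remark}\label{rem:finite}
A morphism in a Serre quotient is a fraction, and to say that it is zero, monic or epic is to say that one more object vanishes. Hence finitely many morphisms in $\cL_M$, with finitely many such properties, are already present in $\Ab(A)/Z$ for a single $Z$ with $Z(M)=0$. We always take $Z_0$ to be a direct summand of $Z$.
\end{remark}

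We will return to the following example, which shows that a parameter of a family can be invisible in $\cL_M$.

\begin{ex}\label{ex:running}
Let $A=\kk[x,\epsilon]/(\epsilon^2)$ and $Z_0=\ker\epsilon/\im\epsilon$. For $K=\kk(X,Y)$, let $M=K[\epsilon]/(\epsilon^2)$, with $x$ acting as $X+\epsilon Y$. This is the generic member of a two-parameter family of indecomposables. In $\cL_M$, the object $U$ is a self-extension of the simple object $S=U/\epsilon U$.

The $\kk$-linear automorphism $1+\epsilon Y\partial_X$ of $M$ conjugates $X$ to $X+\epsilon Y$. So the $A$-module $M$ is a direct sum of copies of $\kk(X)[\epsilon]/(\epsilon^2)$, with $x$ acting as $X$. It follows that $\End(S)=\kk(X)$.
\end{ex}

The next lemma lets us pass from a point to a family.

\begin{lemma}\label{lem:spread}
Let $M$ be an $A$-$K$-bimodule of finite dimension over a division algebra $K$. Let $Z,F_1,\dots,F_r$ be coherent functors with $Z(M)=0$. Fix $K$-bases of $M$ and of the $F_i(M)$, and put $d_i=\dim_KF_i(M)$.

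For every subalgebra $R\subseteq K$ containing a certain finite set, the $R$-span $M_R$ of the basis of $M$ is a sub-bimodule, and
\[
Z(M_R\otimes_RN)=0,\qquad F_i(M_R\otimes_RN)\cong N^{d_i},
\]
naturally in the left $R$-module $N$. Any morphism $F_i\to F_j$ in $\Ab(A)/Z$ acts on these spaces by the same matrix as it does at $M$, and this matrix has entries in $R$.
\end{lemma}

\begin{proof}
The first claim holds since $A$ is finitely generated. For coherent $F$ there is a map
\[
\beta_F\colon F(M_R)\otimes_RN\to F(M_R\otimes_RN),
\]
natural in $F$ and $N$. We claim that for $R$ large, $F(M_R)$ is free of finite rank and $\beta_F$ is bijective for all $N$. This property persists when $R$ is enlarged.

A representable $F$ is the kernel of a morphism $U^a\to U^b$. At $M$, this morphism is a matrix $P\diag(1,\dots,1,0,\dots,0)Q$ with $P,Q$ invertible over $K$. The claim holds once $R$ contains the entries of $P^{\pm1}$ and $Q^{\pm1}$. A general $F$ is the cokernel of a morphism between representable functors. Then $\beta_F$ is bijective by right exactness, and the same normal form makes $F(M_R)$ free for larger $R$.

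Taking $N=K$ gives $F(M)=F(M_R)\otimes_RK$. After enlarging $R$ again, a given basis of $F(M)$ is a basis of $F(M_R)$. Apply this to $Z$ and the $F_i$. Since $Z$ vanishes on $M_R$ and on $M_R\otimes_RN$, the maps $\beta_F$ are also natural for fractions, that is, for morphisms in $\Ab(A)/Z$.
\end{proof}

For $a,b\in K$, let $W(a,b)$ be the right $K$-space $W=K^2$ together with the five lines $W_i=w_iK$, where
\[
w_1=(1,0),\quad w_2=(0,1),\quad w_3=(1,1),\quad w_4=(1,a),\quad w_5=(1,b).
\]

\begin{lemma}\label{lem:five}
Let $M$ be a $K$-point. Suppose that an object $F\in\cL_M$ with subobjects $F_1,\dots,F_5$ evaluates to $W(a,b)^m$. Then $F_1$ has two endomorphisms that act on $F_1(M)\cong K^m$ as left multiplication by $a$ and $b$.
\end{lemma}

\begin{proof}
We have $F=F_1\oplus F_2$. For $i\geq3$, the subobject $F_i$ is the graph of a morphism $f_i\colon F_1\to F_2$, and $f_3$ is invertible. All of this can be checked at $M$. Take $f_3^{-1}f_4$ and $f_3^{-1}f_5$.
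\end{proof}

\subsection{Modules as injective objects}

Let $M$ be a point, and let $\cG_M$ be the category of left exact functors $\cL_M\to\Mod\kk$.

\begin{prop}[{\cite[Chapter~II]{Gab62}}]
The category $\cG_M$ is a Grothendieck category in which every object is a union of subobjects of finite length. The Yoneda embedding identifies $\cL_M^{\mathrm{op}}$ with the objects of finite length. The injective objects are the exact functors.
\end{prop}

We use the same letter for $F\in\cL_M$ and its image in $\cG_M$, keeping in mind that arrows are reversed. By Proposition~\ref{prop:free}, the injective objects $I$ are the $A$-modules killed by every coherent functor that kills $M$, and
\[
F(I)=\Hom_{\cG_M}(F,I).
\]
In particular, suppose a division algebra $K$ acts on $I$ from the right, and $S(I)$ is finite dimensional over $K$ for each simple $S$. Then $I$ is a $K$-point.

Since every object of $\cL_M$ is a subquotient of some $U^n$, the socle series of any object of $\cG_M$ is finite, with at most as many steps as the length of $U$. An endomorphism that kills the socle lowers this series by one step. Thus, for the injective hull $I$ of a simple object $S$,
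\begin{equation}\label{eq:hull}
\End_{\cG_M}(I)\to\End_{\cG_M}(S)\ \text{ is surjective with nilpotent kernel.}
\end{equation}

\subsection{Curves and the free field}

By a \emph{curve field} we mean a finitely generated field extension of $\kk$ of transcendence degree at most one. This includes $\kk$ itself.

\begin{lemma}\label{lem:curve}
Let $L$ be a curve field.
\begin{enumerate}
\item For any field $K\supseteq\kk$, the ring $K\otimes L$ is a Dedekind domain or a field. Its proper quotients are finite dimensional over $K$.
\item Every surjection of $\kk$-algebras onto $L$ with nilpotent kernel has a section that is an algebra homomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
If $L\neq\kk$, then $K\otimes L$ is a localization of the coordinate ring of a smooth, geometrically integral affine curve over $K$. This gives (1). Hence the Hochschild cohomology $\Ext^2_{L\otimes L}(L,-)$ vanishes, so square-zero extensions of $L$ split. Now (2) follows by induction.
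\end{proof}

Let $\DD$ be the free skew field over $\kk$ on two generators $u,v$. We use the following facts due to Amitsur and Cohn.

\begin{prop}[{\cite{Ami66,Coh06}; see also \cite{KV12}}]\label{prop:D}
\leavevmode
\begin{enumerate}
\item The center of $\DD$ is $\kk$.
\item $\DD$ is the universal localization of $\kk\langle u,v\rangle$ at the square matrices that are invertible over $\DD$.
\item Every element of $\DD$ is represented by a rational expression in $u,v$ that is defined at some pair of square matrices over $\kk$. An expression representing $0$ vanishes at every pair of matrices at which it is defined.
\end{enumerate}
\end{prop}

Let $\Gamma_n\subseteq\Mat_{2n}(\free)$ be the finite dimensional algebra of block matrices $\left(\begin{smallmatrix}P&Q\\0&P'\end{smallmatrix}\right)$, where $P,P'\in\Mat_n(\kk)$ and the entries of $Q$ lie in $\kk+\kk s+\kk t$. We write $e_{ij}$ for the matrix units.

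\begin{lemma}\label{lem:Gamma}
Let $R\subseteq\DD$ be a finitely generated subalgebra containing $u$ and $v$. For some $n$ there is a homomorphism $R\to\Gamma_n$ whose restriction to $\kk\langle u,v\rangle$ is surjective.
\end{lemma}

\begin{proof}
Choose rational expressions for the generators of $R$. The pairs of $n\times n$ matrices at which all of them are defined form a Zariski open set, invariant under conjugation. It is non-empty for some $n\geq2$, since the domain of each expression is closed under direct sums. So it contains pairs $(P_1,P_2)$ and $(P_1',P_2')$ such that $P_1$ and $P_1'$ are diagonal with $2n$ distinct eigenvalues altogether, and $P_2$ and $P_2'$ have no zero entries. Let $Q$ have three entries $1,s,t$ and zeros elsewhere, and send
\[
u\mapsto\begin{pmatrix}P_1&0\\0&P_1'\end{pmatrix},\qquad v\mapsto\begin{pmatrix}P_2&Q\\0&P_2'\end{pmatrix}.
\]
An element of $\Gamma_n$ is invertible when its diagonal blocks are, so all our expressions are defined at this pair. As $\Gamma_n$ embeds in a matrix algebra over $\kk$, their values satisfy the relations of $R$ by Proposition~\ref{prop:D}(3). Polynomials in $u$ give all $e_{ii}$, and these generate $\Gamma_n$ together with the elements $e_{ii}ve_{jj}$.
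\end{proof}

\section{The tame--wild dichotomy}

We first make the second part of Theorem~\ref{thm:intro} precise.

\begin{defn}\label{def:defwild}
We call $\cC$ \emph{definably wild} if there are an $A$-$\free$-bimodule $T$, free of finite rank over $\free$, a coherent functor $Z$ with $Z_0$ as a summand, and an object $\Psi\in\Ab(A)/Z$ with two endomorphisms, such that the following hold.
\begin{enumerate}
\item For every $\free$-module $N$, we have $Z(T\otimes_{\free}N)=0$, and there is a natural isomorphism $\Psi(T\otimes_{\free}N)\cong N$ under which the two endomorphisms act as $s$ and $t$.
\item In $\Ab(A)/Z$, the object $U$ has a finite filtration with all factors isomorphic to $\Psi$.
\end{enumerate}
\end{defn}

\begin{lemma}\label{lem:defwild}
If $\cC$ is definably wild, then it is wild.
\end{lemma}

\begin{proof}
By (1), the functor $T\otimes_{\free}-$ maps $\fd\free$ into $\cC$, and $N$ is determined by its image. Suppose that $N$ is indecomposable and $T\otimes_{\free}N=M_1\oplus M_2$. Then $Z$ vanishes on both summands, and $N\cong\Psi(M_1)\oplus\Psi(M_2)$. So $\Psi(M_i)=0$ for some $i$, and $M_i=0$ by (2).
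\end{proof}

\subsection{Wildness from the free field}

A family from which we can recover $N$ may still have summands that the recovery does not see. The following proposition removes them. It works because $\DD$, unlike a commutative field in two variables, lifts along nilpotent extensions.

\begin{prop}\label{prop:freefield}
Let $M$ be a $\DD$-point. Suppose that a non-zero object $F\in\cL_M$ has endomorphisms $\xi,\eta$ that act on $F(M)\cong\DD^m$ as left multiplication by $u,v$. Then $\cC$ is definably wild.
\end{prop}

\begin{proof}
\emph{Step 1: a simple object with endomorphism ring $\DD$.} A matrix of polynomials in $\xi,\eta$ is invertible in $\cL_M$ if its value at $M$ is. By Proposition~\ref{prop:D}(2), we get a homomorphism $\DD\to\End(F)$, and $\DD$ acts on $\DD^m$ by scalar matrices.

The $\DD$-bimodule $\DD$ is simple with endomorphism ring $\kk$. So for a finite dimensional $\kk$-space $V$, all sub-bimodules of $\DD\otimes V$ have the form $\DD\otimes V'$. This applies to the value of the socle of $F$, so we may assume that $F$ is semisimple. It also applies to $\End(F)\subseteq\DD\otimes\Mat_m(\kk)$, so $\End(F)=\DD\otimes E$ for a subalgebra $E\subseteq\Mat_m(\kk)$. Since $\End(F)$ is semisimple, so is $E$. For a primitive idempotent $e\in E$ we have $eEe=\kk$. Hence $S=eF$ is simple with $\End(S)=\DD$.

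\emph{Step 2: removing the other simple objects.} Let $M'$ be the injective hull of $S$ in $\cG_M$. Using \eqref{eq:hull}, lift $u$ and $v$ to endomorphisms of $M'$. A matrix that is invertible modulo a nilpotent ideal is invertible. So by Proposition~\ref{prop:D}(2), the lifts extend to a right action of $\DD$ on $M'$. Now $S(M')$ is the regular bimodule $\DD$, and all other simple objects vanish on $M'$. Thus $M'$ is a $\DD$-point, and in $\cL_{M'}$ the object $U$ has a filtration with all factors isomorphic to $S$.

\emph{Step 3: spreading out.} By Remark~\ref{rem:finite}, this filtration and the endomorphisms $\xi,\eta$ of $S$ exist in $\Ab(A)/Z$ for some $Z$ with $Z(M')=0$. Lemma~\ref{lem:spread} gives a finitely generated subalgebra $R\subseteq\DD$ containing $u,v$ such that, for all $R$-modules $N$, the functor $Z$ kills $M'_R\otimes_RN$ and $S(M'_R\otimes_RN)\cong N$, with $\xi,\eta$ acting as $u,v$. Choose $R\to\Gamma_n$ as in Lemma~\ref{lem:Gamma}, and put
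\[
T=M'_R\otimes_R\free^{2n}.
\]
For a $\free$-module $N$ we then have $S(T\otimes_{\free}N)\cong N^{2n}$, on which $\xi,\eta$ act through the surjection $\kk\langle u,v\rangle\to\Gamma_n$.

The kernel of this surjection is a finitely generated ideal, since $\Gamma_n$ is finite dimensional. Its generators give endomorphisms of $S$, whose images vanish on every $T\otimes_{\free}N$. After adding these images to $Z$, the algebra $\Gamma_n$ acts on $S$. Put $\Psi=e_{11}S$ and $\Psi'=e_{n+1,n+1}S$, so that $S\cong\Psi^n\oplus(\Psi')^n$.

The elements $e_{1,n+1}$, $se_{1,n+1}$ and $te_{1,n+1}$ give morphisms $f_1,f_s,f_t\colon\Psi'\to\Psi$. Their values at $T\otimes_{\free}N$ are the maps $1,s,t\colon N\to N$. Add the kernel and cokernel of $f_1$ to $Z$. Then $S\cong\Psi^{2n}$, and $\Psi$ with the endomorphisms $f_sf_1^{-1}$ and $f_tf_1^{-1}$ satisfies Definition~\ref{def:defwild}.
\end{proof}

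\subsection{Wildness from two definable parameters}

\begin{prop}\label{prop:two}
Let $K$ be a field and $M$ a $K$-point. Suppose that commuting endomorphisms $x,y$ of some $F\in\cL_M$ have a common eigenvector in $F(M)$, whose eigenvalues $X,Y\in K$ are algebraically independent over $\kk$. Then $\cC$ is definably wild.
\end{prop}

\begin{proof}
\emph{Step 1: reduction to a plane.} Apply Remark~\ref{rem:finite} and Lemma~\ref{lem:spread}, with the eigenvector as a basis element and with a finitely generated $R$ containing $X,Y$. A residue field $K'$ of $R\otimes_{\kk[X,Y]}\kk(X,Y)$ at a maximal ideal is finite over $\kk(X,Y)$. The point $M_R\otimes_RK'$, viewed over $\kk(X,Y)$, again satisfies the hypothesis. So we may assume $K=\kk(X,Y)$.

Split off the common generalized eigenspace for $(X,Y)$ in $F(M)$, and spread out again. We obtain $R=\kk[X,Y,h^{-1}]$, for a non-zero polynomial $h$, and free $R$-modules $V_0\neq0$ and $V_1$ of finite rank, each carrying commuting operators $x,y$, such that
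\[
F(M_R\otimes_RN)\cong(V_0\oplus V_1)\otimes_RN
\]
for all $R$-modules $N$. Here $(x-X)^e=(y-Y)^e=0$ on $V_0$ for some $e\geq1$. On $V_1$, the identity is a combination of $x-X$ and $y-Y$ with coefficients in $R[x,y]$. Subtracting constants from $x,X$ and from $y,Y$, we may assume $h(0,0)\neq0$.

\emph{Step 2: a grid representation.} Take the five subspace system $W(u,v)$ over $\DD$. Put $g=3e$ and $(a_i,b_i)=(ig,(6-i)g)$ for $1\leq i\leq5$. Define a representation $N$ of the grid $\{0,\dots,6g-1\}^2$ by
\[
N_{(a,b)}=W\Big/\sum_{(a_i,b_i)\leq(a,b)}W_i,
\]
with the canonical surjections as structure maps. We regard $N$ as a bigraded $\kk[X,Y]$-module. Since $X$ and $Y$ act nilpotently, it is an $R$-$\DD$-bimodule, and $M''=M_R\otimes_RN$ is a $\DD$-point. Note that
\begin{equation}\label{eq:plateau}
N_{(a_i+p,\,b_i+q)}=W/W_i\qquad\text{for }0\leq p,q<3e.
\end{equation}

In $\cL_{M''}$, put $\bar F=F/(xF+yF)$, and let $\bar F_i\subseteq\bar F$ be the image of the kernel of $x^{a_i+e}y^{b_i+e}$. We claim that these objects evaluate to a non-zero direct sum of copies of $W(u,v)$. Lemma~\ref{lem:five} and Proposition~\ref{prop:freefield} then finish the proof.

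\emph{Step 3: decoding.} Write $E=V_1\otimes_RN$. Then $E=(x,y)E+(X,Y)E$, and $X,Y$ are nilpotent, so $E=(x,y)E$. Thus $V_1$ contributes nothing to $\bar F(M'')$.

The $R$-module $\bar V=V_0/(x,y)V_0$ is killed by $X^e$ and $Y^e$, so it is finite dimensional over $\kk$. It is non-zero, because $x$ and $y$ act nilpotently on $V_0/(X,Y)V_0$. As $N/(X^e,Y^e)N=W\otimes\kk[X,Y]/(X^e,Y^e)$, we get
\[
\bar F(M'')=\bar V\otimes_RN=\bar V\otimes W.
\]

On $V_0$, the binomial formula shows that $x^{a+e}$ is a multiple of $X^a$ and that $X^{a+e}$ is a multiple of $x^a$, in the commutative ring of operators $R[x,y]$. The same holds for $y$ and $Y$. Hence, on $V_0\otimes_RN$,
\[
\ker X^{a_i}Y^{b_i}\ \subseteq\ \ker x^{a_i+e}y^{b_i+e}\ \subseteq\ \ker X^{a_i+2e}Y^{b_i+2e}.
\]
Since $V_0$ is free, the outer terms are obtained by tensoring the corresponding kernels on $N$ with $V_0$. By \eqref{eq:plateau}, both of those kernels equal $W_i$ in every degree $(p,q)$ with $p,q<e$. So both outer terms have image $\bar V\otimes W_i$ in $\bar V\otimes W$. Therefore $\bar F_i(M'')=\bar V\otimes W_i$, as claimed.
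\end{proof}

\begin{cor}\label{cor:curve}
Suppose that $\cC$ is not definably wild, and let $M$ be a point over a field. Then the endomorphism ring of every simple object $S\in\cL_M$ is a curve field.
\end{cor}

\begin{proof}
The module $M$ is defined over a finitely generated subfield $K_0$, and extending scalars does not change $\cL_M$. So the division algebra $\End(S)$ embeds in a matrix ring over $K_0$. By Kaplansky's theorem on polynomial identities, it is finite dimensional over its center $L$.

The elements of $L$ generate a commutative $K_0$-algebra of matrices, so they have a common eigenvector over a finite extension $K_1$ of $K_0$. The eigenvalues give an embedding $L\to K_1$. Thus $L$ is finitely generated, and it has transcendence degree at most one by Proposition~\ref{prop:two}. By Tsen's theorem, $\End(S)=L$.
\end{proof}

\subsection{Wildness from torsion in extension groups}

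Corollary~\ref{cor:curve} does not suffice for tameness, as Example~\ref{ex:running} shows. In that example $x$ acts on all of $U$, so the class of $U$ in $\Ext^1(S,S)$ is killed by $x\otimes1-1\otimes x$. We now show that such torsion always leads to wildness.

For a field $K$, distinct elements $X,Y\in K$ and $n\geq6$, we define a pair of $K[\tau]$-modules $B\subseteq C$. With the notation of $W(X,Y)$, let
\begin{equation}\label{eq:pair}
B=W\otimes_KK[\tau]/(\tau^n),\qquad
C=\Big(B\oplus\bigoplus_{i=1}^5K[\tau]c_i\Big)\Big/\big(\tau^{2i}c_i-\tau^iw_i\mid 1\leq i\leq5\big).
\end{equation}

\begin{lemma}\label{lem:decode}
Let $M$ be a $K$-point, let $\Sigma\subseteq F$ in $\cL_M$, and let $\tau$ be an endomorphism of $F$ preserving $\Sigma$. Suppose that the pair of $K[\tau]$-modules $\Sigma(M)\subseteq F(M)$ is the direct sum of $B\subseteq C$ and a pair of the form $J\subseteq J\oplus J'$. Then some object of $\cL_M$ evaluates to $K$ and has endomorphisms acting as $X$ and $Y$.
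\end{lemma}

\begin{proof}
For $1\leq i\leq5$, let $\Sigma_i\subseteq\Sigma/\tau\Sigma$ be the image of the preimage of $\tau^{2i}F$ under $\tau^i\colon\Sigma\to F$. This construction respects direct sums of pairs.

We claim that for $B\subseteq C$ it gives $W_i\subseteq W$. The pair is graded, with $W$ in degree $0$, $\tau$ in degree $1$ and $c_i$ in degree $-i$. So we must find the $w\in W$ with $\tau^iw\in\tau^{2i}C_{-i}$. The space $\tau^{2i}C_{-i}$ is spanned by the elements $\tau^{i+l}c_l$ with $l\geq i$. Those with $l>i$ are linearly independent modulo $B$, while $\tau^{2i}c_i=\tau^iw_i$. Since $i<n$, the condition is $w\in W_i$.

For $J\subseteq J\oplus J'$, the construction gives the image of $\ker\tau^i$ in $J/\tau J$, which increases with $i$. Put $H=\Sigma_4\cap\Sigma_5$. Its value is zero on the first summand, and contains the values of $\Sigma_1$ and $\Sigma_2$ on the second. Hence $(\Sigma_1+\Sigma_2+H)/H$, together with its intersections with the $(\Sigma_i+H)/H$, evaluates to $W(X,Y)$. Now apply Lemma~\ref{lem:five}.
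\end{proof}

\begin{prop}\label{prop:torsion}
Suppose that $\cC$ is not definably wild, and let $M$ be a point over a field. Let $S,S'$ be simple objects of $\cG_M$, with endomorphism fields $L,L'$. Then $\Ext^1_{\cG_M}(S',S)$ is a torsion-free $L\otimes L'$-module.
\end{prop}

\begin{proof}
Suppose not. Then $L\otimes L'$ is not a field, so $L$ and $L'$ both have transcendence degree one. We will construct a point to which Proposition~\ref{prop:two} applies.

\emph{Step 1: an extension with an action of $L$.} By Lemma~\ref{lem:curve}(1), a non-zero torsion element generates a submodule of finite dimension $r$ over $L'$. An $L'$-basis of this submodule defines an extension
\[
0\to S\to F\to\Sigma\to0,\qquad\Sigma=(S')^r,
\]
in $\cG_M$. The basis elements are linearly independent, so $\soc F=S$, and we have an embedding $\iota\colon F\to I$ into the injective hull of $S$. Their span is stable under $L$, so every element of $L$ extends to an endomorphism of $F$, and then to one of $I$. By \eqref{eq:hull} and Lemma~\ref{lem:curve}(2), there is an action of $L$ on $I$ that preserves $F$ and extends the action on $S$.

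Now $F(I)=\Hom(F,I)$ is an $L$-$L$-bimodule. The element $\iota$ commutes with $L$ and restricts to a generator of $S(I)=L$. Therefore
\begin{equation}\label{eq:split}
F(I)=L\iota\oplus\Sigma(I)\qquad\text{as bimodules.}
\end{equation}
Let $I'$ be an injective hull of $S'$, with an action of $L'$ lifting the one on $S'$. If $S'\cong S$, we take $S'=S$ and $I'=I$ with the same action.

\emph{Step 2: a new point.} Let $K=L(X,Y)$ be a rational function field over a second copy of $L$, and let $O=K\otimes L$. Let $\mm$ be the kernel of the multiplication map $O\to K$. Choose a separating transcendence element $z\in L$, write $z_0$ for the same element in $K$, and put $\tau=1\otimes z-z_0\otimes1$. Then $\tau$ is a uniformizer at $\mm$, so $O/\mm^j=K[\tau]/(\tau^j)$ for all $j$.

The $L'$-$L$-bimodule $\Sigma(I')$ is non-zero and finite dimensional over $L'$. So it is a torsion $L\otimes L'$-module, and hence finite dimensional over $L$ as well. Let $P_0=\Hom_L(\Sigma(I'),O/\mm^6)$, a $K\otimes L'$-module of finite dimension over $K$. Define exact functors with $K$-action by
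\[
H=O\otimes_LI=K\otimes I,\qquad H'=P_0^2\otimes_{L'}I'.
\]
The action of $L$ on $F$ and $\Sigma$ makes their values on any functor with $K$-action into $O$-modules. We call this the \emph{outer} action; every $K$-linear natural transformation respects it.

Evaluation is a surjection $P_0\otimes_{L'}\Sigma(I')\to O/\mm^6$ of $O$-modules of finite length. So $\Sigma(H')$ has a direct summand $B=(O/\mm^n)^2$ for some $n\geq6$. We identify it with the module $B$ of \eqref{eq:pair}. Moreover, $\Sigma(H')$ is a direct summand of the $O$-module $F(H')$. If $S'\not\cong S$ the two are equal, and otherwise this follows from \eqref{eq:split}.

The element $\tau^iw_i\in B$ is a morphism $\Sigma\to H'$. Since $H'$ is injective, its composite with $F\to\Sigma$ extends to a morphism $I\to H'$, which kills $S=\soc I$. These five morphisms extend to a $K$-linear morphism $g\colon H^5\to H'$. Let $\theta=\diag(\tau^2,\tau^4,\dots,\tau^{10})$ act on $H^5$ through the tensor factor $O$, and define
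\[
M'=\coker\big((\theta,-g)\colon H^5\to H^5\oplus H'\big)
\]
pointwise. Since $\theta$ is pointwise injective, $M'$ is an exact functor. It is an extension of $V\otimes_LI$ by $H'$, where $V=\bigoplus_iO/(\tau^{2i})$. So it is finite dimensional over $K$, and thus a $K$-point.

\emph{Step 3: its value on $F$.} By \eqref{eq:split}, we have $F(H)=O\iota\oplus\Sigma(H)$. This decomposition is respected by the outer action and by the action through the tensor factor, and the two actions agree on $O\iota\cong O$. The map $g$ kills $\Sigma(H)^5$, because $\Sigma$ is semisimple and so maps into $\soc I$. It sends the $i$-th copy of $\iota$ to $\tau^iw_i$.

Write $\Sigma(H')=B\oplus J_1$ and $F(H')=\Sigma(H')\oplus J_2$, and put $J_3=V\otimes_L\Sigma(I)$. We obtain
\[
\Sigma(M')=B\oplus J_1\oplus J_3\ \subseteq\ F(M')=C'\oplus J_1\oplus J_2\oplus J_3,
\]
where $C'$ is the $O$-module obtained from $B$ by adjoining elements $c_i$ with $\tau^{2i}c_i=\tau^iw_i$. The $\mm$-primary part of $C'$ contains $B$ and is the module $C$ of \eqref{eq:pair}. Hence, as a pair of $K[\tau]$-modules, $\Sigma(M')\subseteq F(M')$ is the direct sum of $B\subseteq C$ and a pair $J\subseteq J\oplus J'$.

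\emph{Step 4: making $\tau$ an endomorphism.} In $\cL_{M'}$ we have a subobject $\Sigma\subseteq F$ preserved by the endomorphism $z$. But $\tau=z-z_0$ involves a scalar outside $\kk$, so we must specialize. Choose bases adapted to the above decomposition, using the monomials $\tau^jw_1$, $\tau^jw_2$ and $\tau^jc_i$ for $B\subseteq C$. Apply Lemma~\ref{lem:spread} with a finitely generated $R\subseteq K$ containing $z_0,X,Y$.

These three elements are algebraically independent, so the image of $\Spec R$ in $\Spec\kk[z_0,X,Y]$ contains a dense open set. Thus some prime of $R$ lies over $(z_0-\lambda)$, for some $\lambda\in\kk$. In its residue field $K''$, the elements $X,Y$ remain algebraically independent. The point $M'_R\otimes_RK''$, with the endomorphism $z-\lambda$ of $F$, satisfies the hypothesis of Lemma~\ref{lem:decode}. By Proposition~\ref{prop:two}, $\cC$ is definably wild, a contradiction.
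\end{proof}

\subsection{Rigidity and tameness}

We now show that, in the absence of both sources of wildness, a point is determined by its socle. For a simple object $S$ we write $L_S=\End(S)$.

\begin{lemma}\label{lem:rigid}
Suppose that $\cC$ is not definably wild, and let $M$ be a point over a field. Let $K$ be a field, and let $I,I'$ be injective objects of $\cG_M$ with $K$-action, such that all $S(I')$ are finite dimensional over $K$. Then every family of $K\otimes L_S$-linear maps $S(I)\to S(I')$, indexed by the simple objects, is induced by a $K$-linear morphism $I\to I'$.
\end{lemma}

\begin{proof}
Every semisimple object $Q$ is naturally isomorphic to $\bigoplus_S\Hom(S,Q)\otimes_{L_S}S$. So the given family is a $K$-linear morphism $\soc I\to\soc I'$. Let $0=I_0\subseteq I_1\subseteq\dots\subseteq I_\ell=I$ be the socle series, and put $Q_j=I_j/I_{j-1}$.

We claim that $\Hom(S,Q_{j+1})$ is torsion-free over $K\otimes L_S$ for $j\geq1$. Since $Q_j$ is the socle of $I/I_{j-1}$, the connecting map
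\[
\Hom(S,Q_{j+1})=\Hom(S,I/I_j)\to\Ext^1(S,Q_j)
\]
is injective. As $S$ has finite length, $\Ext^1(S,-)$ commutes with direct sums. Hence
\[
\Ext^1(S,Q_j)\cong\bigoplus_{S'}\Hom(S',Q_j)\otimes_{L_{S'}}\Ext^1(S,S').
\]
By Proposition~\ref{prop:torsion}, $\Ext^1(S,S')$ is flat over $L_{S'}\otimes L_S$, and so it is a filtered colimit of free modules. For any $K\otimes L_{S'}$-module $P$, the module $P\otimes_{L_{S'}}(L_{S'}\otimes L_S)=P\otimes L_S$ is free over $K\otimes L_S$. So $\Ext^1(S,Q_j)$ is flat over $K\otimes L_S$, and the claim follows.

Now let $f\colon I_j\to I'$ be $K$-linear, with $j\geq1$. Pushing out $I_j\subseteq I_{j+1}$ along $f$ gives an exact sequence
\[
0\to I'\to E\to Q_{j+1}\to0
\]
of objects with $K$-action. To extend $f$ to $I_{j+1}$, it suffices to split this sequence $K$-linearly. Since $I'$ is injective, the sequences
\[
0\to S(I')\to\Hom(S,E)\to\Hom(S,Q_{j+1})\to0
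\]
of modules over $O=K\otimes L_S$ are exact. Their right terms are flat by the claim and Lemma~\ref{lem:curve}(1). For $P$ flat and $V$ finite dimensional over $K$, we have $\Ext^1_O(P,V)\cong\Tor_1^O(P,V^*)^*=0$, where $*$ denotes the $K$-dual. So these sequences split. The splittings assemble to a $K$-linear section $Q_{j+1}\to\soc E$, and we conclude by induction on $j$.
\end{proof}

\begin{prop}\label{prop:descent}
Suppose that $\cC$ is not definably wild. Let $K$ be an algebraically closed field, and let $M$ be a $K$-point that is indecomposable as a bimodule. Then $M\cong M_1\otimes_LK$ for some curve field $L\subseteq K$ and some $L$-point $M_1$.
\end{prop}

\begin{proof}
We view $M$ as an injective object of $\cG_M$. By Lemma~\ref{lem:rigid}, the local ring $\End_{A\otimes K}(M)$ surjects onto $\prod_S\End_{K\otimes L_S}(S(M))$. No $S(M)$ is zero. So there is only one simple object $S$, and with $L=L_S$, the $K\otimes L$-module $V=S(M)$ is indecomposable.

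Hence $V\cong(K\otimes L)/\mm^j$ for a maximal ideal $\mm$ with residue field $K$. This ideal corresponds to an embedding $L\subseteq K$. With respect to this embedding, $V\cong K\otimes_LV_1$, where $V_1=(L\otimes L)/\Delta^j$ and $\Delta$ is the kernel of the multiplication map.

Let $I$ be the injective hull of $S$, with an action of $L$ provided by \eqref{eq:hull} and Lemma~\ref{lem:curve}(2). Put $M_1=V_1\otimes_LI$. This is an $L$-point with $S(M_1)=V_1$. By Lemma~\ref{lem:rigid}, there is a $K$-linear morphism $M\to M_1\otimes_LK$ that is bijective on the only simple object $S$. Both functors are exact, so it is an isomorphism.
\end{proof}

\begin{thm}\label{thm:main}
For a constructible subcategory $\cC\subseteq\fd A$, the following are equivalent.
\begin{enumerate}
\item $\cC$ is not tame.
\item $\cC$ is definably wild.
\item $\cC$ is wild.
\item There is an algebraic family of indecomposables in $\cC$, parametrized by a surface, in which each isomorphism class occurs only finitely often.
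\end{enumerate}
\end{thm}

\begin{proof}
The implication (2)$\Rightarrow$(3) is Lemma~\ref{lem:defwild}. For (3)$\Rightarrow$(4), apply $T\otimes_{\free}-$ to the one-dimensional modules.

For (4)$\Rightarrow$(1), compare the given family with a family over a curve. The pairs of parameters that give isomorphic modules form a constructible set. Its projection to the curve has finite fibers, so its projection to the surface has dimension at most one. Hence finitely many curves cannot cover the given family.

For (1)$\Rightarrow$(2), assume that $\cC$ is not definably wild, and fix $d$. Consider the affine variety of $A$-module structures on $\kk^d$. By noetherian induction, it suffices to show that each irreducible closed subset $\mathcal Y$ has a dense open subset in which all indecomposables of $\cC$ belong to one family over a base of dimension at most one.

Let $K$ be an algebraic closure of $\kk(\mathcal Y)$, and let $M$ be the tautological $A$-$K$-bimodule. For any finitely generated $R$ with $\kk[\mathcal Y]\subseteq R\subseteq K$, the fibers of $M_R$ include all modules in a dense open subset of $\mathcal Y$, by Chevalley's theorem. There are three cases.

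If $Z_0(M)\neq0$, then by Lemma~\ref{lem:spread} no fiber lies in $\cC$ once $R$ is large. If $M$ is decomposable as a bimodule, then for large $R$ it decomposes into non-zero $R$-free summands, and so all fibers decompose. Otherwise $M\cong M_1\otimes_LK$ by Proposition~\ref{prop:descent}. Spread out $M_1$ to a bimodule $T_1$ over a finitely generated subalgebra $R_1\subseteq L$, which has dimension at most one. For large $R$ containing $R_1$ we have $M_R\cong T_1\otimes_{R_1}R$. So every fiber of $M_R$ is a fiber of $T_1$.
\end{proof}

\section{Applications of the dichotomy to quiver representations}

\subsection{Representations with constraints}

\begin{cor}\label{cor:constraints}
For a finite poset, the representations satisfying any finite list of constraints as in Example~\ref{ex:constraints} form a tame or a wild category. The same holds for the monomorphism category of a finite acyclic quiver over a finite dimensional algebra.
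\end{cor}

\begin{proof}
Since $\Ab(A)$ is abelian, subspaces built from the structure maps are coherent subfunctors. Two of them coincide if and only if their sum modulo their intersection vanishes. This covers the first three constraints, and also the injectivity of the maps $\bigoplus_{j\to i}M_j\to M_i$ defining a monomorphism category.

Over a finite dimensional algebra, $\Ext^i(X,-)$ is coherent, as one sees from a projective resolution of $X$. Similarly, the $\kk$-dual of $\Ext^i(-,X)$ agrees on $\fd A$ with the coherent functor $\Tor_i(X^*,-)$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{ex}\label{ex:elliptic}
Consider the representations $(\alpha,\beta,\gamma)$ of the quiver with three parallel arrows in which $\alpha$ is invertible, and $\alpha^{-1}\beta$ and $\alpha^{-1}\gamma$ commute and satisfy the equation of a smooth affine curve of positive genus. This subcategory is constructible, and equivalent to the category of finite length sheaves on the curve. So it is tame. Its two-dimensional objects are parametrized by the curve, so finitely many rational families do not cover them.
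\end{ex}

\subsection{Torsion and cotorsion classes}

As in \cite{BBOS20}, cotorsion pairs $(\mathcal X,\mathcal Y)$ in $\fd A$ are assumed to be complete. Such a pair is \emph{hereditary} if $\Ext^2(\mathcal X,\mathcal Y)=0$. A \emph{cotorsion torsion triple} $(\mathcal X,\mathcal Y,\mathcal F)$ consists of a cotorsion pair $(\mathcal X,\mathcal Y)$ and a torsion pair $(\mathcal Y,\mathcal F)$.

\begin{cor}\label{cor:homological}
Let $A$ be finite dimensional. Each of the following categories is tame or wild.
\begin{enumerate}
\item Either part of a hereditary cotorsion pair in $\fd A$.
\item Any of the three parts of a cotorsion torsion triple in $\fd A$.
\item The modules of projective dimension at most $n$.
\item The Gorenstein projective modules, if $A$ is Iwanaga--Gorenstein.
\end{enumerate}
\end{cor}

\begin{proof}
As in the previous proof, it suffices to describe each category by the vanishing of finitely many groups $\Ext^i(X,-)$ or $\Ext^i(-,X)$.

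In (1), the class $\mathcal X$ is contravariantly finite and resolving. By \cite[Proposition~3.8]{AR91}, its objects are the summands of modules filtered by the minimal right $\mathcal X$-approximations of the simple modules. So $\mathcal Y=\ker\Ext^1(X,-)$, where $X$ is the direct sum of these approximations. The argument for $\mathcal X$ is dual.

In (2), the objects of $\mathcal X$ have projective dimension at most one \cite[Section~2]{BBOS20}, so (1) applies to $\mathcal X$ and $\mathcal Y$. If $A\to X$ is a left $\mathcal Y$-approximation, then every object of $\mathcal Y$ is a quotient of a power of $X$. Hence $\mathcal F=\ker\Hom(X,-)$.

For (3), use $\Ext^{n+1}(-,A/\operatorname{rad}A)$. For (4), use $\Ext^i(-,A)$ for $i$ between $1$ and the injective dimension of $A$.
\end{proof}

\subsection{Undecidability of wild algebras}

Coherent functors are the quotients of pairs of positive primitive formulas, and their morphisms are the maps definable by such formulas \cite[Chapter~10]{Pre09}. So the vanishing of $Z$ is a first-order sentence, and $\Psi$ in Definition~\ref{def:defwild} is an interpretation functor in the sense of \cite{GP16}.

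\begin{cor}\label{cor:prest}
Let $A$ be a finitely generated $\kk$-algebra such that $\fd A$ is wild. Then there is an essentially surjective interpretation functor from a finitely axiomatizable class of $A$-modules to $\Mod\free$. If $A$ is finite dimensional and $\kk$ is computable, then the theory of $A$-modules is undecidable.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:main}, $\fd A$ is definably wild. The functor $\Psi$, on the class defined by $Z=0$, is essentially surjective by Definition~\ref{def:defwild}(1). Hence a sentence holds in all $\free$-modules if and only if its translation along $\Psi$ holds in all $A$-modules satisfying $Z=0$. The theory of $\free$-modules is undecidable \cite[Chapter~17]{Pre88}, so the theory of $A$-modules is undecidable too.
\end{proof}

Note that we construct one representation embedding with an inverse interpretation functor. We do not prove the stronger statement, discussed in \cite{GP16}, that every representation embedding has one.

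\end{document}
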